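# Uniqueness and non-uniqueness for the fully parabolic Keller–Segel system with measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fully parabolic Keller–Segel system in the plane, when the initial density is a finite measure and the initial chemoattractant lies in a scale-invariant class containing $BMO$. We prove that the solution is unique for every such chemoattractant if and only if the measure has no atoms. One atom, of arbitrarily small mass, is enough to produce a continuum of smooth positive solutions. Thus, in contrast with the parabolic-elliptic model, no mass threshold guarantees uniqueness. The proof is based on a new family of non-radial self-similar solutions, which we show to be hyperbolic and unstable.

## 1. Introduction

The fully parabolic Keller–Segel (KS) model in the plane reads
$$
\begin{cases}\partial_t\rho=\Delta\rho-\operatorname{div}(\rho\nabla v),\\ \varepsilon\partial_t v=\Delta v+\rho-\alpha v.\end{cases}\tag{1.1}
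$$
Here $\rho$ is the density of cells and $v$ is the concentration of the chemoattractant. The constants $\varepsilon>0$ and $\alpha\ge0$ are arbitrary and fixed throughout. The system is the gradient flow of
$$\int(\rho\log\rho-\rho v)+\tfrac12\int(|\nabla v|^2+\alpha v^2)$$
for the distance $D^2=W_2^2(\rho_1,\rho_2)+\varepsilon\|v_1-v_2\|_2^2$. Carrillo, Lisini and Mainini [CLM] used this structure to prove uniqueness of bounded solutions.

Our aim is to decide how far uniqueness extends. For $\alpha=0$ the system is invariant under $(\rho,v)\mapsto(\lambda^2\rho,v)(\lambda^2t,\lambda x)$. The data that respect this scaling are finite measures for $\rho$, and functions with at most logarithmic singularities for $v$. We write
$$P_t=e^{t\Delta/\varepsilon},\qquad \mathcal K_\alpha\sigma(t)=\frac1\varepsilon\int_0^te^{-\alpha(t-s)/\varepsilon}P_{t-s}\sigma_s\,ds .$$

**Definition 1.1.** A function $v^0$ with $(1+|x|)^{-q}v^0\in L^1(\mathbb R^2)$ for some $q$ is *admissible* if
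$$K_0:=\sup_{0<t\le1}\sqrt t\,\|\nabla P_tv^0\|_\infty<\infty .$$

Functions in $BMO$ are admissible. So are, in particular, bounded functions and functions with gradient in weak $L^2$.

**Definition 1.2.** Let $\rho^0$ be a finite nonnegative measure and let $v^0$ be admissible. The couple $(\rho,v)$ is a *solution* on $[0,T]$ with datum $(\rho^0,v^0)$ if

- *i)* $t\mapsto\rho_t\ge0$ is narrowly continuous, $\rho_0=\rho^0$, and $\rho\in L^\infty((\tau,T)\times\mathbb R^2)$ for every $\tau>0$;
- *ii)* $v_t=e^{-\alpha t/\varepsilon}P_tv^0+\mathcal K_\alpha\rho(t)$, and the first equation of (1.1) holds in distributions.

Solutions conserve mass. By parabolic regularity they are smooth for $t>0$, and $\rho>0$ unless $\rho^0=0$. Our main results are the following.

**Theorem 1.3.** *Let $\rho^0$ have no atoms and let $v^0$ be admissible. Then a solution exists for some $T>0$, and any two solutions coincide on their common interval of existence.*

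**Theorem 1.4.** *Let $\rho^0$ be any finite nonnegative measure having at least one atom. Then there exist an admissible $v^0\ge0$ and $T>0$ such that (1.1) has a continuum of distinct solutions on $[0,T]$ with datum $(\rho^0,v^0)$. They all satisfy $\sup_tt\|\rho_t\|_\infty<\infty$.*

*The function $v^0$ is compactly supported and smooth outside finitely many points $x_j$, and $|\nabla v^0|\le C\sum_j|x-x_j|^{-1}$. For any given $p<2$, it can be taken arbitrarily small in $W^{1,p}$.*

Hence *uniqueness holds for all admissible $v^0$ if and only if $\rho^0$ has no atoms*. Neither theorem restricts the mass. Behind Theorem 1.4 there is a symmetry breaking phenomenon, which we state in polar coordinates.

**Theorem 1.5.** *There is an absolute constant $m_0>0$ with the following property. Let $\alpha=0$, $M>0$, and let $N\ge1+M/m_0$ be an integer. There is $\kappa>0$ such that, for all large $A$, the datum*
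$$\rho^0=M\delta_0,\qquad v^0=A(\kappa\cos N\theta-\log|x|)$$
*generates at least $N$ distinct global self-similar solutions.*

We now compare these statements with earlier work. After [CLM], uniqueness of free energy solutions with mass below $8\pi$ was proved in [EM] for $\varepsilon=0$ and in [CM] for $\varepsilon>0$. See [H] for data in $L^1\times\dot H^1$.

For $\varepsilon=0$, uniqueness extends to measures. Bedrossian and Masmoudi [BM] proved well-posedness whenever all atoms have mass below $8\pi$, building on the theorem of Gallagher and Gallay [GG] for the Navier–Stokes equations. Lisini and Mainini [LM] recently treated measure data for dominating nonlinear diffusion. For $\varepsilon>0$, singular data have been handled under smallness conditions involving the data and $\varepsilon$; see [BGK, CEM]. Theorem 1.4 shows that the theorem of [BM] has no fully parabolic counterpart in the full scale-invariant class, even if $8\pi$ is replaced by a smaller number.

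The known examples of non-uniqueness require large densities. Biler, Corrias and Dolbeault [BCD] found multiple radial self-similar solutions of (1.1) with mass above $8\pi$, for $\varepsilon$ large. For $\varepsilon=0$, non-uniqueness appears in the continuation after blow-up [LSV]. It also appears in dimensions $3$ to $9$, by a recent result of Luongo and Pappalettera [LP], whose instability mechanism is not available in the plane. To our knowledge, Theorems 1.4 and 1.5 give the first examples below the critical mass. Our $v^0$ is unbounded, and we do not settle what happens when $\rho^0$ has atoms and $v^0$ is bounded or zero.

The mechanism is the following. An atom spreads on the scale $\sqrt t$, and on this scale the initial signal forms $N$ equal wells of width $A^{-1/2}$. A mass $m$ sitting in one well deepens it by about $\frac m{4\pi}\log A$. However small $m$ is, this feedback beats entropy when $A$ is large, and the cells can choose which wells to fill.

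The passage from an unstable self-similar solution to non-uniqueness is the scheme of Jia and Šverák [JS], also used in [LP]. The splitting of the datum into large atoms and a remainder comes from [GG, BM]. The new points are the construction of the profiles and their spectral analysis. The linearized operator is not self-adjoint, and it has exponentially slow modes. Moreover, a general measure approaches its atoms at small scales with no rate, so we must exclude spectrum on the whole imaginary axis.

Section 2 collects the linear estimates and states the properties of the profiles. Theorem 1.3 is proved in Section 3, and Theorems 1.4 and 1.5 in Section 4. The construction of the profiles is postponed to Section 5, and their spectral analysis to Section 6.

## 2. Preliminary notions

### 2.1. Estimates for the chemoattractant

Set $[\sigma]:=\sup_{t<T}t^{3/4}\|\sigma_t\|_4$. The standard bounds for the gradient of the heat kernel give
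$$\sqrt t\,\|\nabla\mathcal K_\alpha\sigma(t)\|_\infty\le C_1[\sigma],\qquad \sqrt t\,\|\nabla(\mathcal K_\alpha-\mathcal K_0)\sigma(t)\|_\infty\le Ct[\sigma],\tag{2.1}$$
$$\|\nabla\mathcal K_\alpha\sigma(t)\|_{4/3}\le C\int_0^t(t-s)^{-3/4}\|\sigma_s\|_1\,ds,\tag{2.2}$$
$$|\nabla\mathcal K_\alpha\sigma(t,x)|\le \frac Cr\sup_s\|\sigma_s\|_1\quad\text{if }\sigma=0\text{ on }(0,t)\times B(x,r).\tag{2.3}$$
Moreover $\nabla\mathcal K_\alpha\sigma$ is continuous for $t>0$ when $[\sigma]<\infty$.

### 2.2. The linear equation with a critical drift

Consider
$$\partial_t\rho=\Delta\rho-\operatorname{div}(\rho b).\tag{2.4}$$
We recall the local boundedness estimate; see [AS]. If $\rho\ge0$ is a bounded solution on $(t-\ell^2,t]\times B(x,\ell)$, and $|b|\le L/\ell$ there, then
$$\ell^2\rho_t(x)\le C(L)\sup_{t-\ell^2<s\le t}\rho_s(B(x,\ell)).\tag{2.5}$$
In particular, if $|b|\le L/\sqrt s$ on $(t/2,t]\times B(x,\sqrt t)$, then with $c_L=2C(L)$,
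$$t\rho_t(x)\le c_L\sup_{t/2<s\le t}\rho_s(B(x,\sqrt t)).\tag{2.6}$$

**Lemma 2.1.** *Let $b$ be continuous on $(0,T]\times\mathbb R^2$, with $|b|\le K/\sqrt t$ and $K\ge1$. For every finite measure $\mu\ge0$, equation (2.4) has a unique nonnegative narrowly continuous solution $\rho=\rho[b,\mu]$ starting from $\mu$. It is bounded for $t\geq\tau>0$, and for all $r,R>0$,*
$$\rho_t(B(x,r))\le\mu\big(B(x,r+(2K+R)\sqrt t)\big)+\mu(\mathbb R^2)e^{-R^2/4}.\tag{2.7}$$
*There are $\gamma,C>0$, depending only on $K$, such that if $b'$ satisfies the same assumptions and $\rho'=\rho[b',\mu]$, then*
$$\|\rho_t-\rho'_t\|_1\le C\int_0^t(t-s)^{-1/2}(s/t)^{\gamma-1/2}\|(b-b')_s\,\rho'_s\|_1\,ds.\tag{2.8}$$

*Proof.* Suppose first that $b$ is smooth up to $t=0$, with bounded derivatives. The law of $dX=b\,dt+\sqrt2\,dB$ gives a solution $\rho$. The bound $|X_t-X_0|\le2K\sqrt t+\sqrt2|B_t|$ yields (2.7) and tightness.

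Let $\partial_s\zeta+\Delta\zeta+b\cdot\nabla\zeta=0$, with smooth final datum $|\zeta_t|\le1$. We claim that
$$\|\nabla\zeta_s\|_\infty\le C(t-s)^{-1/2}(s/t)^{\gamma-1/2}.\tag{2.9}$$
For $s\ge t/2$ this is the usual estimate for bounded drifts.

For $s<t/2$, start two diffusions from $x$ and $y$ at time $s$, and couple them by reflection [LR]. Until they meet, their distance satisfies $dr\le2K\tau^{-1/2}d\tau+2\sqrt2\,dB$. Let
$$\Psi(\xi)=\xi+e^{8K^2}(1-e^{-K\xi}).$$
Considering $\xi\le8K$ and $\xi\ge8K$ separately, we find
$$4\Psi''+(2K-\xi/2)\Psi'\le-\xi/4\le-\gamma\Psi,\qquad \gamma:=1/(4\Psi'(0)).$$
Hence $\tau^\gamma\Psi(r_\tau/\sqrt\tau)$ is a supermartingale. Since $\Psi(\xi)\ge\xi$, the bound at time $t/2$ gives
$$|\zeta_s(x)-\zeta_s(y)|\le C(s/t)^\gamma\Psi(|x-y|/\sqrt s),$$
which proves (2.9).

By duality, (2.8) holds for this $\rho$ and for any solution $\rho'$ with drift $b'$, with the total variation norm in place of the $L^1$ norm. Now approximate a general $b$, locally uniformly, by smooth drifts obeying the same bound. Since $s^{\gamma-1}$ is integrable, dominated convergence shows that the approximate solutions form a Cauchy sequence and converge to any solution with drift $b$. The estimates, including (2.6), pass to the limit. ∎

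We will also use an elementary fact: as $r\to0$, $\sup_x\mu(B(x,r))$ tends to the mass of the largest atom of $\mu$.

### 2.3. Self-similar variables

Given $N\ge2$ and $\kappa>0$, let
$$v^*=\kappa\cos N\theta-\log|x|,\qquad G=P_1v^*-\max P_1v^*.$$
Then $G$ is smooth, $|\nabla G|\le C/(1+|y|)$, and $\sqrt t\,\nabla P_tv^*(x)=\nabla G(x/\sqrt t)$. The signal produced by the density $t^{-1}g(x/\sqrt t)$ when $\alpha=0$ is $(\mathcal Gg)(x/\sqrt t)$, where $\mathcal G$ has the kernel
$$\mathcal G(y,y')=\frac1{4\pi}\int_0^1\exp\Big(-\frac{\varepsilon|y-\sqrt{1-\tau}\,y'|^2}{4\tau}\Big)\frac{d\tau}\tau .$$

A *profile* of mass $M$ is a bounded function $U$ such that, for some $c>0$,
$$U=c\,e^{AG+W-|y|^2/4},\qquad W=\mathcal GU,\qquad\int U=M.\tag{2.10}$$
For $\rho=t^{-1}U(x/\sqrt t)$ and $v=AP_tv^*+W(x/\sqrt t)$ we have $\nabla\rho-\rho\nabla v=-\rho x/2t$. So a profile gives a solution of (1.1) with $\alpha=0$ and datum $(M\delta_0,Av^*)$.

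Fix a profile, and denote by $\|\cdot\|_{p,U}$ the norm of $L^p(U\,dy)$. By (2.1), $\nabla\log U+y/2$ is bounded. An integration by parts then gives
$$\||y|\phi\|_{2,U}\le C(\|\phi\|_{2,U}+\|\nabla\phi\|_{2,U}),$$
so $H^1(U)$ embeds compactly in $L^2(U)$. Let $\nabla^*F=-U^{-1}\operatorname{div}(UF)$ and $\mathcal L=-\nabla^*\nabla$. The operator $\mathcal L$ is self-adjoint, with a spectral gap on
$$H_0=\Big\{\phi\in L^2(U):\int\phi\,U=0\Big\}.$$
Hence $\|e^{\tau\mathcal L}\nabla^*\|\le C\tau^{-1/2}e^{-c\tau}$. For $F$ bounded in $L^2(U)$, the function
$$\mathcal SF(s)=\int_0^\infty e^{\tau\mathcal L}\nabla^*F(s-\tau)\,d\tau$$
is the only solution of $\partial_s\phi=\mathcal L\phi+\nabla^*F$ which is bounded in $H_0$.

Let $X=L^\infty(\mathbb R;H_0\cap L^4(U))$. Then
$$\|\mathcal SF\|_X\le C\sup_s\|F(s)\|_{4,U}.\tag{2.11}$$
Indeed, suppose that $F$ vanishes for very negative $s$. Testing with truncations of $\phi^3$ gives
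$$\frac d{ds}\|\phi\|_{4,U}^4+6\int\phi^2|\nabla\phi|^2U\le6\|\phi\|_{4,U}^2\|F\|_{4,U}^2 .$$
The Poincaré inequality for $\phi^2$ and the $L^2(U)$ bound yield (2.11). The general case follows by approximation.

In the variables $s=\log t$ and $y=x/\sqrt t$, the density $t^{-1}U(y)\phi(s,y)$ produces through $\mathcal K_0$ the signal
$$\mathbf f\phi(s)=\int_0^\infty Q(\tau)\phi(s-\tau)\,d\tau,\qquad Q(\tau)\phi=\varepsilon^{-1}P_{1-e^{-\tau}}\big[(U\phi)(e^{\tau/2}\cdot)\big].$$
It solves $\varepsilon\partial_sf=\Delta f+\frac\varepsilon2y\cdot\nabla f+U\phi$. The heat kernel bounds give
$$\begin{aligned}\|Q(\tau)\phi\|_{H^1}&\le C(1+\tau^{-1/2})e^{-\tau/2}\|\phi\|_{2,U},\\ \|\nabla Q(\tau)\phi\|_4&\le C(1+\tau^{-3/4})e^{-\tau/2}\|\phi\|_{2,U},\\ \|\nabla Q(\tau)\phi\|_\infty&\le C(1+\tau^{-3/4})e^{-\tau/4}\|\phi\|_{4,U}.\end{aligned}\tag{2.12}$$
The linearization of (1.1) at the self-similar solution is $\phi=\mathcal T\phi$, where $\mathcal T:=\mathcal S\nabla\mathbf f$. Note that $\mathcal T\phi(s)$ depends only on the values of $\phi$ before time $s$.

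**Proposition 2.2.** *There is an absolute constant $m_0>0$ with the following property. Let $M>0$ and $N\ge1+M/m_0$. There is $\kappa>0$ such that, for all large $A$, there exists a profile $U$ of mass $M$ for which:*

- *i) the $N$ rotations of $U$ by multiples of $2\pi/N$ are distinct;*
- *ii) $I-\mathcal T$ is an isomorphism of $X$;*
- *iii) if $N$ is odd, there are $\lambda>0$ and a real $\phi_*\in H_0\cap L^4(U)$, $\phi_*\neq0$, such that $\phi=e^{\lambda s}\phi_*$ solves $\phi=\mathcal T\phi$.*

The proof is given in Sections 5 and 6.

## 3. Densities without atoms: uniqueness

Let $M=\rho^0(\mathbb R^2)$, and fix $\eta>0$ with $C_1M^{1/4}\eta^{3/4}\le1$. For $T\le1$ define
$$\mathcal C_0=\{\sigma:\ 0\le\sigma\le\eta/t,\ \ \|\sigma_t\|_1\le M\ \text{ for a.e. }t\in(0,T)\}.$$
By (2.1), $\sqrt t\,|\nabla\mathcal K_\alpha\sigma|\le1$ on $\mathcal C_0$. We give $\mathcal C_0$ the weak-$*$ topology of $t^{3/4}\sigma$ in $L^\infty(0,T;L^4)$. It is then convex, compact and metrizable, and $\sigma\mapsto\nabla\mathcal K_\alpha\sigma(t,x)$ is continuous for each $(t,x)$.

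*Proof of Theorem 1.3.* We proceed in three steps.

*Step 1: Existence.* For $\sigma\in\mathcal C_0$ let $b=\nabla(e^{-\alpha t/\varepsilon}P_tv^0+\mathcal K_\alpha\sigma)$, so that $\sqrt t\,|b|\le K_0+1$. As $\rho^0$ has no atoms, (2.6) and (2.7) show that $\rho[b,\rho^0]\in\mathcal C_0$ for small $T$. The map $\sigma\mapsto\rho[b,\rho^0]$ is continuous, by (2.8) and dominated convergence. The Schauder–Tychonoff theorem gives a solution.

*Step 2: Every solution satisfies $t\|\rho_t\|_\infty\to0$ as $t\to0$.* Let $\eta_0>0$. By narrow continuity and the absence of atoms, there is $t_1\le1$ such that $\rho_t(B(x,\sqrt{t_1}))\le\eta_0$ for all $x$ and all $t\le t_1$. Fix $\tau\in(0,t_1)$ and let
$$S=\sup_{\tau<t\le t_1}(t-\tau)\|\rho_t\|_\infty<\infty .$$

Suppose $S>4$. Choose $(t_*,x_*)$ with $(t_*-\tau)\rho_{t_*}(x_*)\ge S/2$, and set $\ell^2=(t_*-\tau)/S$. Then $\rho\le2\ell^{-2}$ for $t_*-2\ell^2\le t\le t_*$. For $t_*-\ell^2\le t\le t_*$ it follows that
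$$|\nabla v_t|\le\frac{K_0}\ell+CM\int_0^{t-\ell^2}\frac{ds}{(t-s)^{3/2}}+\frac C{\ell^2}\int_{t-\ell^2}^t\frac{ds}{(t-s)^{1/2}}\le\frac L\ell ,$$
with $L=L(\varepsilon,M,K_0)$. Now (2.5) gives $1/2\le C(L)\eta_0$, which is false for small $\eta_0$.

Hence $S\le4$, and letting $\tau\to0$ we see that $t\|\rho_t\|_\infty$ is bounded. By (2.1), Lemma 2.1 applies to $b=\nabla v$. The claim follows from (2.6) and (2.7).

*Step 3: Conclusion.* Let two solutions $\rho,\rho'$ agree up to time $t_0\ge0$, and put $d(t)=\sup_{s\le t}\|\rho_s-\rho'_s\|_1$. By (2.2) and (2.8),
$$d(t)\le C\,d(t)\sup_{t_0<s\le t}\Big(s^{1/2}(s-t_0)^{1/4}\|\rho'_s\|_4\Big)\int_0^1(1-u)^{-1/2}u^{\gamma-1}du .$$
The supremum tends to $0$ as $t\downarrow t_0$. This is clear if $t_0>0$, and it follows from Step 2 if $t_0=0$. So the solutions agree beyond $t_0$, and therefore on their whole common interval. ∎

## 4. Densities with atoms: non-uniqueness

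*Proof of Theorem 1.5.* The functions $v^*$ and $G$ are invariant under the rotation of angle $2\pi/N$, and $\mathcal G$ commutes with rotations. So the $N$ functions in Proposition 2.2 *i)* are all profiles. ∎

*Proof of Theorem 1.4.* We keep $M$, $\eta$ and $\mathcal C_0$ from Section 3.

*Step 1: Choice of $v^0$.* Let $m_1=\eta/(2c_2)$, with $c_2$ the constant of (2.6) for $L=2$. Write
$$\rho^0=\sum_{j=1}^JM_j\delta_{x_j}+\mu,$$
where $J\ge1$, $M_j>0$, $\mu(\{x_j\})=0$, and all atoms of $\mu$ have mass at most $m_1$. For each $j$, apply Proposition 2.2 with mass $M_j$ and an odd $N_j$. We label the resulting objects with the index $j$. Set
$$v^0=\sum_jA_j\,(\chi v_j^*)(\cdot-x_j),$$
where $\chi\geq0$ is a smooth cutoff equal to $1$ near the origin. If the support of $\chi$ is small, $v^0$ has all the stated properties.

*Step 2: The convex set and the drift.* We shall choose $\delta,\delta_1,r,T\in(0,1)$ small, in this order. The constants $C,K,R$ do not depend on them. Let $\mathcal C$ be the set of real tuples $(\phi_1,\dots,\phi_J,\sigma)$ such that
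$$\|\phi_j\|_{X_j}\le\delta,\qquad\sigma\in\mathcal C_0,\qquad\sigma_t(B(x_j,r))\le\delta_1\ \text{ for all $j$ and a.e. }t.$$
It is convex, and it is compact and metrizable for the weak-$*$ topologies. With $y_j=(x-x_j)/\sqrt t$, put
$$\rho^j=t^{-1}U_j(y_j)\big(1+\phi_j(\log t,y_j)\big),\qquad b=\nabla\Big(e^{-\alpha t/\varepsilon}P_tv^0+\mathcal K_\alpha\Big(\sigma+\sum_j\rho^j\Big)\Big).$$
The function $v^0-\sum_jA_jv_j^*(\cdot-x_j)$ has bounded gradient. Using also (2.1), we obtain
$$\sqrt t\,b=\sum_jb_j(\log t,y_j)+\sqrt t\,\nabla\mathcal K_\alpha\sigma+O(\sqrt t),\qquad b_j:=\nabla(A_jG_j+W_j+\mathbf f_j\phi_j).\tag{4.1}$$

The fields $b_j$ are bounded and tend to $0$ as $|y|\to\infty$, uniformly in $s$ and on $\mathcal C$. To check the decay at a point $x$, split $\rho^j$ along the circle of radius $|x-x_j|/2$ around $x_j$. Apply (2.3) to the inner part. Apply (2.1) to the outer part, whose norm $[\,\cdot\,]$ is at most $C\sup_{|y|\ge|y_j|/2}U_j^{3/4}$.

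Consequently there are $K$ and $R$ such that, for small $T$,
$$\sqrt t\,|b|\le K\ \text{ everywhere},\qquad\sqrt t\,|b|\le2\ \text{ where }\min_j|y_j|\ge R.\tag{4.2}$$

Define $e_j(s,y_j)$ by $\sqrt t\,b=b_j+e_j$. It is uniformly bounded. Split $\sigma$ along $\partial B(x_j,r)$ and use (2.1) and (2.3). This gives $|e_j|\le C\delta_1^{1/4}+o(1)$ on bounded sets of $y_j$, where $o(1)\to0$ as $T\to0$, uniformly on $\mathcal C$. Hence
$$\sup_{s<\log T}\|e_j(s)\|_{8,U_j}\le C\delta_1^{1/4}+o(1).\tag{4.3}$$

*Step 3: The remainder.* Let $\tilde\sigma=\rho[b,\mu]$, and choose $r$ such that $\mu(B(x_j,2r))\le\delta_1/2$ for all $j$. By (2.7), for small $T$ we have
$$\tilde\sigma_t(B(x_j,r))\le\delta_1,\qquad\sup_x\sup_{s\le t}\tilde\sigma_s(B(x,\sqrt t))\le2m_1 .$$
We now apply (2.6) and (4.2). If $|y_j|\le R+1$ for some $j$, then $B(x,\sqrt t)\subset B(x_j,r)$, and so $t\tilde\sigma_t(x)\le c_K\delta_1\le\eta$. Otherwise we may take $L=2$, and $t\tilde\sigma_t(x)\le2c_2m_1=\eta$. Thus $\tilde\sigma$ satisfies the constraints imposed on $\sigma$.

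*Step 4: The atoms.* For $s<\log T$ write $\rho[b,M_j\delta_{x_j}]=t^{-1}U_j(1+\Phi_j)$. By (2.6) and (2.7),
$$U_j(1+\Phi_j)\le C\exp\big(-(|y|-1-2K)_+^2/4\big).$$
Since $U_j\ge ce^{-|y|^2/4-C|y|}$, it follows that $0\le1+\Phi_j\le Ce^{C|y|}$. In particular $\|1+\Phi_j\|_{8,U_j}\le C$.

In self-similar variables, (2.4) becomes
$$\partial_s\Phi_j=\mathcal L_j\Phi_j+\nabla^*\big((1+\Phi_j)(\nabla\mathbf f_j\phi_j+e_j)\big).$$
By the Caccioppoli inequality $\Phi_j$ is an energy solution, and it has zero mean. Therefore
$$\Phi_j=\mathcal S_j\big((1+\Phi_j)(\nabla\mathbf f_j\phi_j+e_j)\big).$$
By (2.12) we have $|\nabla\mathbf f_j\phi_j|\le C\delta$. So (2.11) and (4.3) give
$$\|\Phi_j\|_{4,U_j}\le C(\delta+\delta_1^{1/4})+o(1).$$
We insert this bound in the identity
$$\Phi_j-\mathcal T_j\phi_j=\mathcal S_j\big(\Phi_j\nabla\mathbf f_j\phi_j+(1+\Phi_j)e_j\big),$$
and we use Proposition 2.2 *ii)*. We find that
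$$\psi_j:=(I-\mathcal T_j)^{-1}\big(\mathbf 1_{s<\log T}(\Phi_j-\mathcal T_j\phi_j)\big)$$
satisfies
$$\|\psi_j\|_{X_j}\le C(\delta^2+\delta_1^{1/4})+o(1).\tag{4.4}$$

*Step 5: Conclusion.* Take $\lambda$ and $\phi_*$ from Proposition 2.2 *iii)* for $j=1$, with $\|\phi_*\|_{4,U_1}=1$. Let
$$\Theta=e^{\lambda(s-\log T)}\phi_*\mathbf 1_{s<\log T},\qquad \ell(\phi)=c\int_{\log T-1}^{\log T}\!\int\phi\,\phi_*U_1\,dy\,ds,$$
where $c$, independent of $T$, is chosen so that $\ell(\Theta)=1$. Note that $(I-\mathcal T_1)\Theta=0$ for $s<\log T$. For $|a|\le\delta/2$ consider the map
$$(\phi_1,\dots,\phi_J,\sigma)\mapsto\big(\psi_1+(a-\ell(\psi_1))\Theta,\ \psi_2,\dots,\psi_J,\ \tilde\sigma\big).$$
By Step 3 and (4.4), it sends $\mathcal C$ into itself once $\delta,\delta_1,r,T$ are small.

The map is continuous. Indeed, convergence in $\mathcal C$ implies pointwise convergence of $b$. By (2.8) and the uniform bounds, $\tilde\sigma$ and $\Phi_j$ then converge weakly-$*$. The convolution operator $\mathcal T_j$ is weak-$*$ continuous on bounded sets. So is $(I-\mathcal T_j)^{-1}$, by compactness and injectivity.

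Hence the map has a fixed point. At a fixed point, $\sigma=\tilde\sigma$ and $\phi_j=\Phi_j$ for $s<\log T$. Therefore
$$\sigma+\sum_j\rho^j=\rho[b,\rho^0],$$
and $b$ is the gradient of the signal generated by this density. We have found a solution with $t\|\rho_t\|_\infty$ bounded.

Finally, the solution determines $b$, hence $\Phi_1$, hence $\ell(\Phi_1)=a$. Different values of $a$ thus give different solutions. ∎

**Remark 4.1.** Suppose that $\rho^0$ has finite second moment. Each of these solutions satisfies $W_2(\rho_\tau,\rho^0)\le C\sqrt\tau$, and $v_\tau\to v^0$ in $L^2$. Restarting two of them at time $\tau\to0$, we obtain pairs of smooth bounded data whose distance $D$ tends to zero, while their evolutions stay apart. So the stability estimate of [CLM] cannot hold with constants depending only on the mass and on $K_0$.

## 5. Construction of the profiles

We begin with the external potential and the kernel.

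**Lemma 5.1.** *For almost every large $\kappa$, the function $G$ attains its maximum $0$ at exactly $N$ points $e_j=r_*e^{2\pi ij/N}$, with $r_*>0$. These maxima are nondegenerate.*

*Proof.* We have $P_1v^*=G_0(r)+\kappa G_N(r)\cos N\theta$. Here $G_0\to-\infty$ at infinity, $G_N(0)=0$, $G_N(\infty)=1$, and
$$(re^{\varepsilon r^2/4}G_N')'=N^2r^{-1}e^{\varepsilon r^2/4}G_N .$$
The maximum principle gives $G_N\ge0$. Integrating the equation and using analyticity, we get $G_N'>0$ for $r>0$.

For large $\kappa$ the maximum of $G_0+\kappa G_N$ is not attained at $r=0$. The maximum value is convex in $\kappa$. Where it is differentiable, all maximizers have the same value of $G_N$, so the maximizer $r_*$ is unique.

Let $q=-G_0'/G_N'$. Then $q(r_*)=\kappa$, and $(G_0+\kappa G_N)''=-q'G_N'$ at $r_*$. By Sard's theorem this is nonzero for almost every $\kappa$. At $e_j$ the second angular derivative is negative and the mixed derivative vanishes. ∎

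**Lemma 5.2.** *The function $H(y,y')=\mathcal G(y,y')+\frac1{2\pi}\log|y-y'|$ extends continuously to the diagonal, and*
$$0\le\mathcal G(y,y')\le C\big(1+\log_+|y-y'|^{-1}+\log_+|y'|\big).\tag{5.1}$$

*Proof.* Let $d=y-y'$, so that $y-\sqrt{1-\tau}\,y'=d+ay'$ with $0\le a\le\tau$. On bounded sets, the exponent in the definition of $\mathcal G$ equals $-\varepsilon|d|^2/4\tau+O(|d|+\tau)$. The continuity of $H$ follows by comparison with $\int_0^1e^{-\varepsilon|d|^2/4\tau}\tau^{-1}d\tau$.

For (5.1), use $|d+ay'|\ge|d|/2$ when $\tau\le|d|/(2|y'|)$, and bound the exponential by $1$ otherwise. ∎

Fix $\kappa$ as in Lemma 5.1, and set $n=N-1$ and $m=M/n\le m_0$. We shall fill $n$ wells and leave the last one almost empty. Let $B_j=B(e_j,r_0)$, with $r_0$ so small that:

- the closed balls $2B_j$ are disjoint, and $G$ is uniformly concave on each of them;
- $H$ on $B_j\times B_j$, and $\mathcal G$ on $B_i\times B_j$ for $i\ne j$, have oscillation at most $1/(4M)$.

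From now on $j$ runs from $1$ to $n$, and $\Omega=\mathbb R^2\setminus\bigcup_{j\le n}B_j$. In this section and the next, $C$ and $c$ do not depend on $A$, and $o(1)$ refers to $A\to\infty$. Put
$$w=e^{AG-|y|^2/4},\qquad z=\int_{B_j}w,\qquad\mu_j=z^{-1}w\mathbf 1_{B_j}.$$
By symmetry $z$ does not depend on $j$. Moreover $c/A\le z\le C/A$ and $\int w\le Cz$.

**Proposition 5.3.** *If $m_0$ is a small enough absolute constant, then for large $A$ there is a profile $U$ of mass $M$ such that*
$$U\le Cw/z\le CA,\qquad \int_\Omega U\le CA^{-c},\qquad m_j:=\int_{B_j}U=m+o(1).\tag{5.2}$$
*Moreover, $\operatorname{Var}_j(f):=\min_{a\in\mathbb C}\int_{B_j}|f-a|^2U$ satisfies*
$$\operatorname{Var}_j(f)\le\frac14\int_{B_j}|\nabla f|^2,\qquad\operatorname{Var}_j(f)\le CA^{-1/2}\int_{B_j}|\nabla f|^2U.\tag{5.3}$$

*Proof.*

*Step 1: One well.* Let $a_0$ be the smallest eigenvalue of $-\nabla^2G(e_j)$, and set
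$$k=\sqrt{a_0A},\qquad\beta=\frac1{2\pi}\log k.$$
On $B_j$ we use the coordinate $\xi=k(y-e_j)$. In this coordinate the density of $\mu_j$ is dominated by $Ce^{-c|\xi|^2}$. It converges to a centered Gaussian whose larger principal variance is $1$. Looking at the marginal in that direction, we find an *absolute* constant $C_0\ge1$ such that, for large $A$,
$$\sup_{\xi'}\int|\xi-\xi'|^{-1/2}d\mu_j(\xi)\le C_0,\qquad\iint\log^4|\xi-\xi'|\,d\mu_j\,d\mu_j\le C_0 .$$
We define
$$\Lambda=e^2\sqrt{1+C_0},\qquad m_0=\pi/(8\Lambda C_0^{1/4}).$$

Let $\nu=h\mu_j$ be a probability measure with $\|h\|_{L^2(\mu_j)}\le\Lambda$, and let
$$V_\nu(\xi)=-\frac1{2\pi}\int\log|\xi-\xi'|\,d\nu(\xi').$$
By the Cauchy–Schwarz inequality, $V_\nu\le C$ and $\int|V_\nu|\,d\mu_j\le\Lambda C_0^{1/4}/2\pi$. Let $m'\le2m_0$. Using Jensen's inequality, as in [BrM], we get
$$\int e^{2m'V_\nu}d\mu_j\le\sup_{\xi'}\int|\xi-\xi'|^{-m'/\pi}d\mu_j\le1+C_0,\qquad\int e^{m'V_\nu}d\mu_j\ge e^{-1}.\tag{5.4}$$
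Consequently, if $R$ has oscillation at most $1$, the normalized density $e^{m'V_\nu+R}/\int e^{m'V_\nu+R}d\mu_j$ has norm at most $\Lambda$ in $L^2(\mu_j)$.

*Step 2: The fixed point.* Let $\vartheta=k^{-m/8\pi}$. Consider the tuples $((m_j),(h_j),U_\Omega)$ such that:

- $m_j\in[m/2,2m]$;
- $\nu_j=h_j\mu_j$ is as in Step 1;
- $0\le U_\Omega\le\vartheta\,\mathbf 1_\Omega\,w/z$.

They form a convex set, compact for the weak $L^2$ topologies. Let $U=\sum_jm_j\nu_j+U_\Omega$ and $W=\mathcal GU$.

By (5.1), $\|\mathcal GU_\Omega\|_\infty\le C\vartheta\log A=o(1)$. The density of $\mu_j$ is bounded by $C$ outside $\frac12B_j$, so (5.1) also gives $W\le C$ on $\Omega$. By the choice of $r_0$, on $B_j$ we have
$$W=m_j(\beta+V_{\nu_j})+R_j,\qquad|R_j|\le C,\qquad\operatorname{osc}R_j\le1.\tag{5.5}$$
Let $Z_j=\int_{B_j}we^W$. By (5.4) and (5.5),
$$a_j:=\log(Z_j/m_j)=\log z+\beta m_j+E_j,\qquad|E_j|\le C .$$
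We denote averages over $j$ by a bar, and define
$$\tilde h_j=\frac{ze^W}{Z_j},\qquad\tilde U_\Omega=e^{-\bar a}we^W\mathbf 1_\Omega,\qquad\tilde m_j=\frac1n\Big(M-\int U_\Omega\Big)-\frac{E_j-\bar E}\beta .$$

Step 1 gives $\|\tilde h_j\|_{L^2(\mu_j)}\le\Lambda$, and clearly $\tilde m_j=m+o(1)$. Since $e^{-\beta m/2}=\vartheta^2$, we also have $\tilde U_\Omega\le C\vartheta^2w/z$. Thus the set is mapped into itself for large $A$. Weak convergence of the tuples implies bounded pointwise convergence of $W$, so the map is continuous. It therefore has a fixed point.

At the fixed point $\int U=M$ and $\beta(m_j-\bar m)+E_j-\bar E=0$, that is, $a_j=\bar a$ for all $j$. Hence $U=e^{-\bar a}we^W$ on the whole plane, which is (2.10). The bounds (5.2) follow from the construction and from $V_{\nu_j}\le C$.

*Step 3: The Poincaré inequalities.* Let $f$ be real, and let $\phi=f-\int f\,d\nu_j$. Extend $f$ to the plane by inversion in $\partial B_j$, which doubles its Dirichlet integral. Since $\phi\nu_j$ has zero mass,
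$$\|\phi\nu_j\|_{\dot H^{-1}}^2=-\frac1{2\pi}\iint\log|\xi-\xi'|\,\phi(\xi)\phi(\xi')\,d\nu_j\,d\nu_j\le\frac{\Lambda C_0^{1/4}}{2\pi}\int\phi^2d\nu_j .$$
Now $\int\phi^2d\nu_j=\int f\phi\,d\nu_j$, so duality gives
$$\int\phi^2d\nu_j\le\frac{\Lambda C_0^{1/4}}\pi\int_{B_j}|\nabla f|^2 .$$
Multiplying by $m_j\le2m_0$, we obtain the first inequality in (5.3).

By the Brascamp–Lieb inequality [BL], the uniformly log-concave measure $e^{AG}dy$ on $B_j$ has Poincaré constant at most $C/A$. By (5.5), $W-|y|^2/4$ has oscillation at most $2m\beta+C$ on $B_j$. Including this factor in the measure multiplies the constant by at most $Ce^{2m\beta}\le CA^{1/2}$. This proves the second inequality. ∎

Since $B_N\subset\Omega$, (5.2) shows that exactly one of the $N$ wells is almost empty. This proves Proposition 2.2 *i)*.

## 6. The linearized problem

*Proof of Proposition 2.2 ii) and iii).* Let $U$ be the profile of Proposition 5.3. The operator $\mathcal T$ is a convolution in time, with kernel
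$$T(\tau)=\int_0^\tau e^{\tau'\mathcal L}\nabla^*\nabla Q(\tau-\tau')\,d\tau'.$$
By Section 2.3, $\|T(\tau)\|\le C_Ae^{-c_A\tau}$ on $H_0$. For $\operatorname{Re}\lambda\ge0$, its Laplace transform is
$$\widehat T(\lambda)\phi=(\lambda-\mathcal L)^{-1}\nabla^*\nabla f,\qquad f=\widehat Q(\lambda)\phi\in H^1(\mathbb R^2),$$
where $f$ satisfies
$$\varepsilon\lambda f=\Delta f+\tfrac\varepsilon2y\cdot\nabla f+U\phi.\tag{6.1}$$
The operator $\widehat T(\lambda)$ maps $H_0$ boundedly into $H^1(U)$, so it is compact. It is norm continuous in $\lambda$. It tends to $0$ as $|\lambda|\to\infty$, because $\|(\lambda-\mathcal L)^{-1}\nabla^*\|\le|\lambda|^{-1/2}$.

*Step 1: Three estimates.* Write
$$\mathcal N(f)=\|\nabla f\|_2^2+\tfrac\varepsilon2\|f\|_2^2,\qquad p_j=\int_{B_j}\phi\,U.$$
We denote by $A^{o(1)}$ any quantity bounded by $C_\epsilon A^\epsilon$ for every $\epsilon>0$. Assume $\|\phi\|_{2,U}=1$ and $\mathcal N(f)\le1$.

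The space $H^1(\mathbb R^2)$ embeds in $L^q$ for all $2\le q<\infty$, and $U\le CA$. So Hölder's inequality gives
$$\|f\|_{4,U}\le A^{o(1)}.\tag{6.2}$$
Subtracting from $f$ its mean on each $B_j$, and using (5.2) and (5.3), we get
$$\Big|\int\phi\bar fU\Big|\le\frac12+A^{o(1)}\sum_j|p_j|+o(1).\tag{6.3}$$

Let $\zeta_j$ equal $1$ on $B(e_j,A^{-1/4})$ and $0$ outside $B_j$, and be harmonic in between. By direct computation and by (5.2),
$$\|\zeta_j\|_{H^1(\mathbb R^2)}=o(1),\qquad\int\phi\,\zeta_jU=p_j+o(1).\tag{6.4}$$

*Step 2: There is no spectrum on the imaginary axis.* Suppose that $\phi=\widehat T(i\omega)\phi$, with $\omega\in\mathbb R$ and $\|\phi\|_{2,U}=1$. All the estimates below are uniform in $\omega$. With $\psi=\phi-f$, the equation reads
$$i\omega\phi=\mathcal L\psi.\tag{6.5}$$
Testing it with $\bar\psi$ gives
$$i\omega\Big(1-\int\phi\bar fU\Big)=-\|\nabla\psi\|_{2,U}^2 .$$
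Hence $\operatorname{Re}\int\phi\bar fU=1$. This also holds when $\omega=0$, because $\psi$ is then constant.

Next we test (6.1) with $\bar f$ times a cutoff, and let the cutoff tend to $1$. Altogether,
$$\mathcal N(f)=\operatorname{Re}\int\phi\bar fU=1,\qquad\|\nabla\psi\|_{2,U}^2\le|\omega|A^{o(1)}.\tag{6.6}$$

We also need the bound $\|\psi\|_{4,U}\le2\|f\|_{4,U}$, an instance of the classical $L^p$ resolvent estimate for symmetric diffusions. It is clear if $\omega=0$. Otherwise, test (6.5) with $\varrho\bar\psi$, where $\varrho=\min(|\psi|,L)^2$. The term $Z=\int\nabla\psi\cdot\nabla(\varrho\bar\psi)\,U$ satisfies $|\operatorname{Im}Z|\le\operatorname{Re}Z$, and
$$i\omega\int\varrho|\psi|^2U+Z=-i\omega\int\varrho f\bar\psi\,U .$$
Taking real and imaginary parts, we get $\int\varrho|\psi|^2U\le2\int\varrho|f||\psi|U$. The bound follows from Hölder's inequality, on letting $L\to\infty$. Together with (5.2) and (6.2), it yields
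$$\int_\Omega|\phi|^2U=o(1).\tag{6.7}$$

Suppose first that $|\omega|\le1$. Testing (6.1) with $\zeta_j$ and using (6.4), we find $p_j=o(1)$. By (5.3) and (6.6), $\operatorname{Var}_j(\psi)=o(1)$. Therefore
$$1=\sum_j\Big(\operatorname{Var}_j(\phi)+\frac{|p_j|^2}{m_j}\Big)+\int_\Omega|\phi|^2U=\sum_j\operatorname{Var}_j(f)+o(1)\le\frac14+o(1),\tag{6.8}$$
which is impossible for large $A$.

Suppose now that $|\omega|\ge1$. Test (6.5) with a fixed cutoff, equal to $1$ on $B_j$ and supported in $2B_j$. On $2B_j\setminus B_j$ we have $U\le Ce^{-cA}$, so (6.6) gives $|p_j|\le Ce^{-cA}$. Then (6.3) contradicts (6.6).

We conclude that, for large $A$, the operator $I-\widehat T(i\omega)$ is injective for every $\omega$. By compactness it is invertible. Its inverse is bounded uniformly in $\omega$, by continuity and decay at infinity.

*Step 3: Proof of ii).* In this step $A$ is fixed and constants may depend on it. By Plancherel's theorem, $I-\mathcal T$ is invertible on $L^2(\mathbb R;H_0)$.

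Conjugating $\mathcal T$ by the weight $\varpi=e^{-c'|s-s_0|}$ changes it by an operator of norm at most
$$C\int_0^\infty e^{-c_A\tau}(e^{c'\tau}-1)\,d\tau .$$
For small $c'$, $I-\mathcal T$ is therefore invertible on $L^2(\varpi^2ds;H_0)$, uniformly in $s_0$. This space does not depend on $s_0$, and it contains $X$.

Given $h\in X$, the unique solution of $\phi=h+\mathcal T\phi$ in this space satisfies
$$\|\mathcal T\phi(s_0)\|_{2,U}\le C\|\varpi\phi\|_{L^2(\mathbb R;H_0)}\le C\|h\|_X$$
for every $s_0$. So $\phi\in L^\infty(\mathbb R;H_0)$. By (2.11) and (2.12), $\mathcal T$ maps this last space boundedly into $X$. Hence $\|\phi\|_X\le C\|h\|_X$.

*Step 4: Proof of iii).* We work in the real space $H_0$, and compute the Leray–Schauder index of $I-\widehat T(0)$. Let $\Pi$ be the orthogonal projection of $L^2(U)$ onto $H_0$, and set
$$f_0=\widehat Q(0)\phi,\qquad f_1=(-\Delta+\varepsilon/2)^{-1}(U\phi),\qquad T_t\phi=\Pi\big((1-t)f_0+tf_1\big),\quad 0\le t\le1.$$
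The operators $T_t$ are compact, $T_0=\widehat T(0)$, and $T_1$ is symmetric. Moreover $\int\phi f_iU=\mathcal N(f_i)$ for $i=0,1$.

We claim that $I-T_t$ is injective for large $A$. Let $\phi=T_t\phi$ with $\|\phi\|_{2,U}=1$, and let $f=(1-t)f_0+tf_1$. Then $\phi-f$ is constant, and
$$1=\int\phi fU=(1-t)\mathcal N(f_0)+t\mathcal N(f_1)\ge\mathcal N(f).$$
In particular $\mathcal N(f_i)\le1$ for at least one $i$. Testing the equation of that $f_i$ with $\zeta_j$ gives $p_j=o(1)$. As in Step 2, we obtain (6.7) and the contradiction (6.8).

It remains to count the eigenvalues of $T_1$ above $1$. Let $E$ be the $(n-1)$-dimensional space of functions in $H_0$ that vanish on $\Omega$ and are constant on each $B_j$.

If $\phi\in E$ has norm $1$, then $|p_j|\ge c$ for some $j$. Since
$$\Big|\int\phi\,\zeta_jU\Big|^2\le\mathcal N(f_1)\,\mathcal N(\zeta_j),$$
(6.4) shows that $\langle T_1\phi,\phi\rangle=\mathcal N(f_1)$ tends to infinity with $A$, uniformly in $\phi$.

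If instead $\phi\in H_0$ has norm $1$ and is orthogonal to $E$, then it has the same mean on every $B_j$. Since $\int\phi\,U=0$, this forces
$$|p_j|\le C\Big(\int_\Omega U\Big)^{1/2}\le CA^{-c}.$$
Applying (6.3) to $f_1/\sqrt{\mathcal N(f_1)}$, we get $\mathcal N(f_1)\le\frac14+o(1)$.

By the min-max principle, $T_1$ has exactly $n-1$ eigenvalues above $1$. So $I-T_1$ has index $(-1)^{n-1}$, and by the claim so does $I-\widehat T(0)$. If $N=n+1$ is odd, this index is $-1$.

On the other hand, $I-\widehat T(\lambda)$ has index $+1$ for large real $\lambda$. Hence there are $\lambda>0$ and a real $\phi_*\ne0$ with $\phi_*=\widehat T(\lambda)\phi_*$. This means that $e^{\lambda s}\phi_*$ solves $\phi=\mathcal T\phi$. Finally $\phi_*\in L^4(U)$, because $\mathcal T$ maps $e^{\lambda s}\phi_*\mathbf 1_{s<0}$ into $X$. ∎
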